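# Surface bundles over surfaces with no multisection

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $g\ge 11$ we construct bundles of closed genus $g$ surfaces over closed surfaces that have no section over any finite cover of the base. This answers a question of Mess in the negative. The same bundles admit no flat structure with area-preserving holonomy, even by homeomorphisms and even over a finite cover. The obstruction is the Euler class of a circle action of the fundamental group of the total space. This class is pulled back from the base, where it violates the Milnor–Wood inequality.

## 1. Introduction

Surfaces are connected and oriented, and bundles are smooth and oriented, unless stated otherwise. We write $\Sigma_g$ for the closed surface of genus $g$.

A *multisection* of a surface bundle $Y\to S$ is a continuous choice of $k\ge1$ distinct unordered points in each fibre. It gives a section over a finite cover of $S$. The bundle is *flat* if its monodromy lifts from the mapping class group to the diffeomorphism (or homeomorphism) group of the fibre. We consider two questions about bundles whose base and fibre are closed surfaces of genus at least two.

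1. Does every such bundle have a multisection? This is Mess's question in Kirby's list [Ki, Problem 2.17].
2. Does every such bundle have a flat structure with area-preserving holonomy? This is the area-preserving case of the flatness problem discussed in [KM, BCS, MT].

### Previous results

Bundles over surfaces with no *section* were found by Endo (see [Hi, §9]) and by Li, Litt, Salter and Srinivasan [LLSS]. Their obstructions are torsion classes and do not exclude multisections. Chen and Salter [CS], completing work of Mess, proved that for $g\geq4$ the universal bundles over moduli space and over Torelli space have no multisection. Their argument does not give an example over a surface.

Morita [Mo1] found bundles over bases of dimension six that are not smoothly flat. Over a surface, Kotschick and Morita [KM] showed that every bundle becomes flat with area-preserving holonomy after a suitable fibre sum. The known obstructions over surfaces require the flat structure to respect extra data, such as a section or a deck transformation [BCS, Ba]. Chen and Markovic [CM] proved that the Torelli group cannot be realized by area-preserving homeomorphisms.

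To my knowledge, no counterexample to either question was known.

### New results

**Theorem A.** *Let $g\ge11$. For every sufficiently large $h$ there is a bundle $\Sigma_g\to Y\to\Sigma_h$ such that, for every finite-index subgroup $\Lambda\le\pi_1\Sigma_h$:*

*(a) the inclusion of $\Lambda$ does not lift to a homomorphism $\Lambda\to\pi_1Y$;*

*(b) the monodromy $\Lambda\to\mathrm{Mod}(\Sigma_g)$ does not lift to an action by homeomorphisms of $\Sigma_g$ that preserves a Borel probability measure.*

*In particular, $Y$ has no multisection and no area-preserving flat structure. Moreover, given $0<\delta<1/(g-1)$, for all sufficiently large $h$ one can choose $Y$ so that (a) and (b) persist after fibre sum with the trivial bundle over any closed surface of genus at most $\delta h$.*

It follows that, for $g\ge 11$, no finite-index subgroup of $\mathrm{Mod}(\Sigma_g)$ is realized by homeomorphisms preserving a probability measure. We do not decide whether our bundles have flat structures without an invariant measure.

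Theorem A is deduced from the following statement.

**Theorem B.** *Let $g\ge 11$ and $t<g/(g-1)$. There are a $\Sigma_g$-bundle $\pi\colon Y\to S$ over a closed surface of genus at least two, a homomorphism $\rho\colon\pi_1Y\to\mathrm{Homeo}_+(S^1)$, and a class $\alpha\in H^2(S;\mathbb R)$ such that the real Euler class of $\rho$ satisfies*
$$\mathrm{eu}(\rho)=\pi^*\alpha,\qquad \langle\alpha,[S]\rangle>t\,|\chi(S)|.$$

Our total spaces are doubles, so they have signature zero. The preprint [Sa, Theorem 6.2] quotes an assertion, attributed there to Hamenstädt, that surface bundles over surfaces of signature zero always have multisections. Theorem A shows that this assertion is incorrect as quoted.

### The idea

The obstruction is modelled on the work of Kawasaki, Kimura, Maruyama, Matsushita and Mimura [KKMMM, Corollary 1.4 and §5.2]. On the universal cover of $\mathrm{Symp}_0$, Reznikov's class is bounded. It is also pulled back, by the flux homomorphism, from an abelian quotient on which no nonzero class is bounded. When Shelukhin's quasimorphism is not extendable, the class is nonzero, and so the flux homomorphism has no section.

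We use a quantitative version of this mechanism. Every degree-two class on a hyperbolic surface group is bounded, so we look for a class whose *norm drops* under pullback. This still obstructs sections, and it survives both finite covers and averaging over an invariant measure (§2).

We start with a variant of the Atiyah–Kodaira manifold. Its second fibration provides a bounded class $c$ that vanishes on the fibres of the first (§3). A flux class measures the failure of $c$ to come from the base. We cancel this flux by removing a fixed number of disjoint sections. The main work (§§4–5) is to construct these sections over a large cover of the base, after adding a number of handles that is negligible compared with the degree of the cover.

## 2. The obstruction

We use three standard facts.

**(E1)** The real Euler class of the discrete group $\mathrm{Homeo}_+(S^1)$ is represented by a cocycle bounded in absolute value by $1/2$ (see [Fr]).

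**(E2)** If $S$ is a closed surface of genus at least two, the fundamental class in $H_2(\pi_1S;\mathbb R)$ has $\ell^1$-seminorm $2|\chi(S)|$ (see [Fr]).

**(E3)** If $E$ is the total space of a bundle with closed fibre of genus at least two, the Euler class of the vertical tangent bundle is the Euler class of a homomorphism $\pi_1E\to\mathrm{Homeo}_+(S^1)$. This homomorphism is the action on the circle at infinity of the fibre group ([Mo2]; see also [BCS, §3]). Conjugating by a reflection changes the sign of the class.

All our surface bundles are aspherical, so we identify their cohomology with that of their fundamental groups.

**Proposition 1.** *Let $\pi\colon Y\to S$ be a $\Sigma_g$-bundle, where $g\geq 2$ and $S$ is closed of genus at least two. Suppose that $\mathrm{eu}(\rho)=\pi^*\alpha$ for some $\rho\colon\pi_1Y\to\mathrm{Homeo}_+(S^1)$, and that $\langle\alpha,[S]\rangle>|\chi(S)|$. Then (a) and (b) of Theorem A hold.*

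*Proof.* The hypothesis passes to finite covers of $S$, so we may take $\Lambda=\pi_1S$. Put $G=\pi_1Y$.

Suppose that (a) or (b) fails. We claim that there are a measure-preserving action of $\Lambda$ on a probability space $(T,\mu)$ and a measurable map $z\colon\Lambda\times T\to G$ such that
$$z(\gamma\gamma',x)=z(\gamma,\gamma'x)\,z(\gamma',x),\qquad \pi_*z(\gamma,x)=\gamma,$$
and each $z(\gamma,\cdot)$ takes finitely many values.

If (a) fails, take $T$ to be a point.

If (b) fails, take $T=\Sigma_g$ with its invariant measure. Consider the pairs $(\gamma,\tilde f)$, where $\tilde f$ is a lift to the universal cover of the homeomorphism by which $\gamma$ acts. They form an extension of $\Lambda$ by $\pi_1\Sigma_g$ with the same outer action as $G$. Since $\pi_1\Sigma_g$ has trivial centre, this extension is isomorphic to $G$ over $\Lambda$. Choose a relatively compact Borel fundamental domain, and let $\tilde x$ denote the lift of $x\in\Sigma_g$ to it. Let $z(\gamma,x)$ be the unique element over $\gamma$ that carries $\tilde x$ to $\widetilde{\gamma x}$. The cocycle identity follows from uniqueness, and the finiteness follows from proper discontinuity. This proves the claim.

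By (E1), $\mathrm{eu}(\rho)$ is represented by an inhomogeneous cocycle $e$ on $G$ with $|e|\le1/2$. Let $a$ be a cocycle representing $\alpha$, and write $e=\pi^*a+dv$ with $v\colon G\to\mathbb R$. Define
$$\bar e(\gamma,\gamma')=\int_T e\big(z(\gamma,\gamma'x),z(\gamma',x)\big)\,d\mu(x),\qquad \bar v(\gamma)=\int_T v(z(\gamma,x))\,d\mu(x).$$
Both integrands take finitely many values. The cocycle identity and the invariance of $\mu$ give $\bar e=a+d\bar v$. Thus $\alpha$ has a representative bounded by $1/2$. By (E2), $\langle\alpha,[S]\rangle\le|\chi(S)|$, a contradiction. ∎

The averaging used here is that of [GG, BM].

## 3. A doubly fibred four-manifold

We identify an oriented closed surface in a closed oriented four-manifold with its Poincaré dual. A dot denotes the intersection pairing.

### 3.1. The flux of a degree-two class

Let $\pi\colon M\to S$ be a bundle over a closed surface with closed fibre $F$. Put $H=H_1(F;\mathbb Z)$ and identify $H^1(F;\mathbb Q)$ with $H_{\mathbb Q}=H\otimes\mathbb Q$ by Poincaré duality. The Serre spectral sequence gives an exact sequence, natural under pullback of bundles:
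$$H^2(S;\mathbb Q)\xrightarrow{\ \pi^*\ }\ker\big(H^2(M;\mathbb Q)\to H^2(F;\mathbb Q)\big)\xrightarrow{\ \mathrm{Fl}\ }H^1(\pi_1S;H_{\mathbb Q}).\tag{1}$$

Concretely, lift a class in the middle term to $H^2(M,F;\mathbb Q)$. Its restriction over a based loop $\gamma$ is an element of $H^2(I\times F,\partial I\times F;\mathbb Q)=H_{\mathbb Q}$. This element is the value at $\gamma$ of a crossed homomorphism representing the flux. We need two standard evaluations, each valid up to a universal sign that will not matter.

**(F1)** If $\xi\in H^1(S;\mathbb Q)$ and $\eta\in H^1(M;\mathbb Q)$, then $\mathrm{Fl}(\pi^*\xi\cup\eta)$ is represented by $\gamma\mapsto\xi(\gamma)\,\eta|_F$. The class $\eta|_F$ is invariant under the monodromy.

**(F2)** Let $s,D$ be sections, with base points joined by a path in $F$. Write $D_*(\gamma)=x(\gamma)s_*(\gamma)$ with $x(\gamma)\in\pi_1F$. Then $\mathrm{Fl}([D]-[s])$ is represented by $\gamma\mapsto[x(\gamma)]$.

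The first is immediate from the description of $\mathrm{Fl}$. For the second, homotope $D$ to agree with $s$ near the base point, and trivialize the bundle over $\gamma$ so that $s$ is constant. Then $D$ is the graph of a loop representing $x(\gamma)$. So $D-s$ is the cycle $[x(\gamma)]$ in $H_1(I\times F)\cong H^2(I\times F,\partial I\times F)$.

### 3.2. The manifold

**Proposition 2.** *There are a bundle $\pi\colon E\to B$, with closed fibre $F$ of genus $4$ and closed base satisfying $b:=-\chi(B)>0$, a section $s$ with trivial normal bundle, and a class $c\in H^2(E;\mathbb Q)$ with the following properties. Write $\Gamma=\pi_1B$ and $K=-e(T_\pi)$, where $T_\pi$ is the vertical tangent bundle.*

*(i) $c$ is the Euler class of a homomorphism $\pi_1E\to\mathrm{Homeo}_+(S^1)$.*

*(ii) $c\cdot[F]=0$, $\ c\cdot[s]=b$, and $c\cdot K=7b$.*

*(iii) A positive integer multiple of $\mathrm{Fl}(c)$ is represented by a homomorphism $\kappa\colon\Gamma\to H^\Gamma$.*

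The important feature is that $c\cdot K=7b$ exceeds $\chi(E)=6b$. A related excess, for the simplicial volume of branched covers, appears in [BC].

*Proof.* We follow Atiyah and Kodaira [At, Ko], but use an involution that reverses orientation.

**The bundle.** Let $\Sigma$ be the orientation double cover of $\mathbb{RP}^2\#\mathbb{RP}^2\#\mathbb{RP}^2$. It has genus two, and its deck involution $\tau$ is free and reverses orientation. Choose a conformal structure for which $\tau$ is anticonformal.

Let $p\colon B\to\Sigma$ be the mod $2$ homology cover. In $B\times\Sigma$, let $C_+$ and $C_-$ be the graphs of $p$ and $\tau p$, oriented by their projections to $B$. They are disjoint.

The class $[C_+]+[C_-]$ vanishes mod $2$. Indeed, it is pulled back from $\Sigma\times\Sigma$ by $p\times\mathrm{id}$, the map $p^*$ vanishes on mod $2$ cohomology in positive degrees, and the intersection number with $\{x\}\times\Sigma$ is $2$. Hence there is a double cover $q\colon E\to B\times\Sigma$ branched along $C_+\cup C_-$. In suitable conformal coordinates $z_1$ on $B$ and $z_2$ on $\Sigma$, its local models are
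$$w^2=z_2-z_1\ \text{ along }C_+,\qquad w^2=z_2-\bar z_1\ \text{ along }C_-.$$

Both projections $\pi\colon E\to B$ and $\pi'\colon E\to\Sigma$ are therefore bundles, with connected fibres of genus at least two. The fibre $F$ of $\pi$ is a double cover of $\Sigma$ branched at two points, so it has genus $4$.

**The section.** The core of one cross-cap lifts to a $\tau$-invariant simple closed curve $\ell\subset\Sigma$. It is nonseparating, because the complement of the core is connected and nonorientable. So there is a smooth retraction $r\colon\Sigma\to\ell$. Parametrize $\ell$ as $\mathbb R/\mathbb Z$ so that $\tau$ acts by adding $1/2$, and put $f=r+1/4$. Then $f(x)\notin\{x,\tau x\}$ for all $x\in\Sigma$.

The graph of $fp$ thus misses $C_\pm$. After replacing $B$ by a connected cover of degree at most two, and pulling back all the data, this graph lifts to a section $s$ of $\pi$. Its normal bundle is $(fp)^*T\Sigma$, which is trivial because $f$ factors through a circle. From now on $B$ and $p$ denote this final base and its map to $\Sigma$, so $b=2\deg p$.

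**The class.** Orient the fibres of $\pi'$ by their projection to $B$, and put $c=-e(T_{\pi'})$. Then (i) follows from (E3).

Let $k_B,k_\Sigma\in H^2(B\times\Sigma)$ be the pullbacks of $-e(TB)$ and $-e(T\Sigma)$. The derivative of $q$ along the fibres of either fibration vanishes transversely on the ramification surfaces $R_\pm=q^{-1}(C_\pm)$, and $q^*[C_\pm]=2[R_\pm]$. Both $R_+$ and $R_-$ meet the fibres of $\pi$ positively. The fibres of $\pi'$ meet $R_+$ positively and $R_-$ negatively. Hence
$$K=q^*\Big(k_\Sigma+\tfrac12([C_+]+[C_-])\Big),\qquad c=q^*\Big(k_B+\tfrac12([C_+]-[C_-])\Big).\tag{2}$$
This gives $c\cdot[F]=0$ and $c\cdot[s]=b$. In $B\times\Sigma$ we have
$$k_B\cdot k_\Sigma=2b,\quad k_B\cdot C_\pm=b,\quad k_\Sigma\cdot C_\pm=\pm b,\quad C_\pm\cdot C_\pm=\mp b,\quad C_+\cdot C_-=0.$$
Since $q$ has degree two,
$$c\cdot K=2\big(2b+b+b-\tfrac b2\big)=7b.$$

Finally, (2) expresses $c$ as the pullback of a class that vanishes on $\{x\}\times\Sigma$. By the Künneth formula, $c$ is the sum of a class pulled back from $B$ and classes of the form $\pi^*\xi\cup\eta$ with $\xi,\eta$ of degree one. Now (F1) gives (iii), after clearing denominators. ∎

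## 4. A lemma on surface braid groups

Fix $n\ge4$. Choose nonzero integers $w_1,\dots,w_n$ such that $w_1=1$, $\sum w_j=0$, and at least three of them equal $\pm1$. For even $n$ take $(1,-1,\dots,1,-1)$. For odd $n$ take $(1,1,-2,1,-1,\dots,1,-1)$.

Let $F$ be the closed surface of genus $4$, with $N=\pi_1F$ and $H=H_1(F;\mathbb Z)$. Let $P$ be the fundamental group of the space of ordered $n$-tuples of distinct points of $F$, based at a tuple in a small disc. Recording the strands gives a surjection $P\to N^n$, written $x\mapsto(x_1,\dots,x_n)$. Define
$$\theta\colon P\to H,\quad \theta(x)=\sum_j w_j[x_j],\qquad L=\ker\theta,\qquad \bar P=P/[L,L].$$

**Lemma 3.** *The kernel of the natural surjection $\bar P\to H^n$ is finite and central.*

*Proof.* By general position, the kernel of $P\to N^n$ is normally generated by meridians $\mu_{ij}=\mu_{ji}$ of the diagonals $\Delta_{ij}\subset F^n$. We orient each meridian as the boundary of a disc meeting $\Delta_{ij}$ positively. We may represent $\mu_{ij}$ by a braid supported in a disc of $F$ that contains only the $i$th and $j$th base points. Let $Z$ be the image in $\bar P$ of the kernel of $P\to N^n$.

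*Step 1: $Z$ is central and is generated by the images of the $\mu_{ij}$.*

Choose $k\notin\{i,j\}$ with $w_k=\pm1$. Every class in $H$ is represented by a loop at the $k$th base point that avoids the other base points and the disc supporting $\mu_{ij}$. Moving the $k$th point along this loop gives a braid that commutes with $\mu_{ij}$. So $\theta$ maps the centralizer of $\mu_{ij}$ onto $H$, and $P$ is generated by this centralizer together with $L$. Since $\mu_{ij}\in L$, its image in $\bar P$ is central.

*Step 2: $\bar P/Z=H^n$.*

We have $\bar P/Z=N^n/[L',L']$, where $L'=\{x\in N^n:\sum w_j[x_j]=0\}$. Given $i$, choose distinct $j,k\ne i$ with weights $\pm1$. For $x\in N$, write $x^{(i)}$ for $x$ placed in the $i$th factor. For $x,y\in N$, the elements
$$x^{(i)}(x^{(j)})^{-w_iw_j}\quad\text{and}\quad y^{(i)}(y^{(k)})^{-w_iw_k}$$
lie in $L'$, and their commutator is $[x,y]^{(i)}$. Thus $[L',L']=[N,N]^n$.

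*Step 3: $Z$ is finite.*

Since $Z$ is finitely generated and abelian, it suffices to show that every homomorphism $\psi\colon Z\to\mathbb Q$ is zero. Put $m_{ij}=\psi(\mu_{ij})$. Applying $\psi$ to commutators in the central extension $\bar P$ defines an alternating bilinear form $\omega$ on $H^n$. We extend it to $H_{\mathbb Q}^n=H\otimes\mathbb Q^n$.

Consider a map of a closed surface to $F^n$, representing a class $z\in H_2(F^n)$. Let $a_k,b_k$ be standard generators of the surface group, with $a_k\cdot b_k=1$, and use the same letters for their images in $H^n$. Then
$$\sum_k\omega(a_k,b_k)=\sum_{i<j}m_{ij}\,(\Delta_{ij}\cdot z).\tag{3}$$
To see this, put the map in general position with respect to the diagonals. In $P$, the product $\prod[a_k,b_k]$ is then a product of conjugates of $\mu_{ij}^{\pm1}$, one for each intersection point, with exponent equal to its sign.

Let $e_1,\dots,e_n$ be the standard basis of $\mathbb Q^n$, and write $xe_i$ for $x\otimes e_i$. Apply (3) to the torus obtained from loops $x,y$ in factors $i\ne j$, with the other coordinates constant. Its intersection number with $\Delta_{ij}$ is $-x\cdot y$. The sign holds because, for a positive basis $v,v'$ of $\mathbb R^2$, the basis $(v,v),(v',v'),(v,0),(0,v')$ of $\mathbb R^2\times\mathbb R^2$ is negative. Its intersection numbers with the other diagonals are zero. Next apply (3) to the $i$th factor $F$. We obtain
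$$\omega(xe_i,ye_j)=-m_{ij}\,(x\cdot y)\quad(i\ne j),\qquad \sum_{k=1}^4\omega(a_ke_i,b_ke_i)=\sum_{j\ne i}m_{ij}.\tag{4}$$

Put $u_i=e_i/w_i$ and $\nu_{ij}=-m_{ij}/(w_iw_j)$, so that $\omega(xu_i,yu_j)=\nu_{ij}\,(x\cdot y)$ for $i\ne j$.

The image of $L$ in $\bar P$ is abelian. So $\omega$ vanishes on pairs of vectors in the kernel of the weighted sum $H_{\mathbb Q}^n\to H_{\mathbb Q}$. For distinct $i,j,k$ this gives $\omega\big(x(u_i-u_j),\,y(u_i-u_k)\big)=0$, that is,
$$\omega(xu_i,yu_i)=\nu_i\,(x\cdot y),\qquad\text{where }\ \nu_i=\nu_{ij}+\nu_{ik}-\nu_{jk}.$$
The left side shows that $\nu_i$ does not depend on $j,k$. Adding the formulas for $\nu_i$ and $\nu_j$ gives $\nu_i+\nu_j=2\nu_{ij}$. The second identity in (4) now reads
$$4w_i^2\nu_i+\tfrac12\sum_{j\ne i}w_iw_j(\nu_i+\nu_j)=0.$$
Divide by $w_i$ and use $\sum_{j\ne i}w_j=-w_i$. With $V=\sum_jw_j\nu_j$, we get
$$3w_i\nu_i+\tfrac12V=0\qquad\text{for every }i.$$
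Summing over $i$ gives $(3+n/2)V=0$. So $V=0$, all $\nu_i$ vanish, and all $m_{ij}$ vanish. Hence $\psi=0$. ∎

Let $m=2|Z|$. In $\bar P$ we have
$$(xy)^m=x^my^m[y,x]^{m(m-1)/2}=x^my^m.$$
So $x\mapsto x^m$ is an endomorphism of $\bar P$ that kills $Z$. It induces a homomorphism $H^n\to\bar P$, which is equivariant for every automorphism of $\bar P$ preserving $Z$. Its restriction to the first factor is a homomorphism
$$J\colon H\to\bar P\qquad\text{with}\qquad\theta(J(a))=ma.\tag{5}$$

## 5. Constructing the sections with few handles

Take $E\to B$, $s$ and $\kappa$ from Proposition 2. Let $X\to B$ be the bundle of ordered $n$-tuples of distinct points in the fibres of $E$, with coordinate maps $\mathrm{pr}_j\colon X\to E$.

Since $s$ has trivial normal bundle, $n$ parallel copies of $s$ give a section $\sigma\colon B\to X$. Hence
$$\Pi:=\pi_1X=P\rtimes\Gamma.$$
Write $\beta\colon\Pi\to\Gamma$ for the projection. The map $\mathrm{pr}_j$ induces
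$$x\,\sigma_*(\gamma)\longmapsto x_j\,s_*(\gamma)\qquad(x\in P,\ \gamma\in\Gamma).\tag{6}$$
In particular, $P\to H^n$ is equivariant for the diagonal monodromy action. It follows that $L$ and $[L,L]$ are normal in $\Pi$, and that $J$ is $\Gamma$-equivariant. The formula $\theta(x\sigma_*(\gamma))=\theta(x)$ extends $\theta$ to a crossed homomorphism $\Pi\to H$, which is constant on cosets of $L$.

Let $A=\kappa(\Gamma)\subset H^\Gamma$, and fix an identification $A=\mathbb Z^r$. Since $\Gamma$ fixes $A$, the map
$$\Phi\colon A\times\Gamma\to\Pi/[L,L],\qquad\Phi(a,\gamma)=J(a)\,\sigma_*(\gamma),$$
is a homomorphism.

**Proposition 4.** *For every sufficiently large integer $\lambda$ there are a closed surface $S_\lambda$ of genus at least two and a based map $\varphi\colon S_\lambda\to X$ such that:*

*(i) $\lambda\,\theta\circ\varphi_*=m\,\kappa\circ\beta\circ\varphi_*$ on $\pi_1S_\lambda$;*

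*(ii) $|\chi(S_\lambda)|=b\lambda^r+O(\lambda^{r-1})$;*

*(iii) for every fixed $\zeta\in H^2(X;\mathbb R)$,*
$$\langle\zeta,\varphi_*[S_\lambda]\rangle=\lambda^r\langle\zeta,\sigma_*[B]\rangle+O(\lambda^{r-1}).$$

*The implied constants do not depend on $\lambda$.*

*Proof.* Give $B$ its standard cell structure, with one vertex, edges $\gamma_1,\dots,\gamma_{b+2}$, and one $2$-cell. Choose an integer $C$ that bounds the sup norm of $\kappa$ on every generator and on every initial segment of the relator. Let $\lambda>2C$.

**The cover.** Let $\hat B\to B$ be the connected cover of degree $\lambda^r$ defined by $\kappa$ mod $\lambda$. Label its vertices by $\Omega=\{0,\dots,\lambda-1\}^r$. The lift of $\gamma_i$ that starts at $u\in\Omega$ ends at the vertex $u'\in\Omega$ determined by
$$u+\kappa(\gamma_i)=u'+\lambda a,\qquad a\in\{-1,0,1\}^r.$$
Call $a$ the *carry* of this edge.

**The map on edges.** For each of the finitely many pairs $(a,i)$, fix a based loop in $X$ whose class in $\Pi/[L,L]$ is $\Phi(a,\gamma_i)$. For $a=0$ choose the loop $\sigma\circ\gamma_i$. These choices are independent of $\lambda$. Map each lift of $\gamma_i$ with carry $a$ to the loop chosen for $(a,i)$.

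Since $\Phi$ is a homomorphism, an edge path from $u$ to $u'$ lying over $\gamma\in\Gamma$ is mapped to a loop whose class in $\Pi/[L,L]$ is
$$\Phi(a,\gamma),\qquad\text{where }\ \lambda a=u+\kappa(\gamma)-u'.\tag{7}$$
For the boundary of a $2$-cell we have $u'=u$ and $\gamma=1$, so $a=0$. Thus the boundary of every $2$-cell is mapped to an element of $[L,L]$.

**The map on faces.** Define the *type* of a $2$-cell to be the sequence of carries along its boundary. The type determines the boundary loop in $X$. The types that occur, as $\lambda$ varies, form a finite set.

If all the carries are zero, map the cell by its projection to $B$ followed by $\sigma$.

For each other type that occurs, write the boundary element as a product of commutators of elements of $L$. This gives a compact surface with one boundary component and a map of it to $X$. The map has the required boundary loop, and it sends the fundamental group of the surface into $L$. Fix one such surface and map for each type, independently of $\lambda$. Replace every cell of that type by a copy of this surface.

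The result is a closed surface $S_\lambda$, obtained from $\hat B$ by adding handles, together with a map $\varphi\colon S_\lambda\to X$. We take all chosen loops and maps to be piecewise smooth.

**Proof of (i).** The crossed homomorphism $\lambda\theta-m\kappa\beta\colon\Pi\to H$ vanishes on $L$. By (5) and (7), it also vanishes on the image of every closed edge path. The group $\pi_1S_\lambda$ is generated by closed edge paths and by loops in the inserted surfaces, joined to the base point by edge paths. Loops of the second kind map into the normal subgroup $L$. The zero set of a crossed homomorphism is a subgroup, so (i) follows.

**Proof of (ii).** The $2$-cells of $\hat B$ are indexed by the initial vertex $u\in\Omega$ of the lifted relator. If every coordinate of $u$ lies in $[C,\lambda-1-C]$, all carries along the boundary vanish. So at most
$$\lambda^r-(\lambda-2C)^r=O(\lambda^{r-1})$$
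cells are replaced. Each replacement adds a bounded number of handles.

**Proof of (iii).** Represent $\zeta$ by a closed $2$-form and integrate it over the pieces of $S_\lambda$. Each unchanged cell contributes $\langle\zeta,\sigma_*[B]\rangle$. Each of the $O(\lambda^{r-1})$ other pieces contributes one of finitely many fixed numbers. ∎

## 6. Proofs of the theorems

### Proof of Theorem B

Take $n=g-7\ge4$. Apply Proposition 4 and homotope $\varphi$ to a smooth map. Let $\pi\colon E_\lambda\to S_\lambda$ be the pullback of $E$ along $S_\lambda\to X\to B$. We keep the names $c$, $K$ and $s$ for their pullbacks. The maps $\mathrm{pr}_j\circ\varphi$ define pairwise disjoint sections $D_1,\dots,D_n$ of $E_\lambda$.

**Cancelling the flux.** Since $\sum w_j=0$, the class
$$D:=\sum_jw_j[D_j]=\sum_jw_j\big([D_j]-[s]\big)$$
vanishes on the fibre. By (F2) and (6), its flux is $\pm[\theta\circ\varphi_*]$. By Proposition 2(iii), a positive multiple of $\mathrm{Fl}(c)$ equals $[\kappa\circ\beta\circ\varphi_*]$.

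Proposition 4(i) therefore shows that $\mathrm{Fl}(c)=q_\lambda\mathrm{Fl}(D)$ for some $q_\lambda\in\mathbb Q$. By (1), there is a class $\alpha\in H^2(S_\lambda;\mathbb Q)$ such that
$$c=q_\lambda D+\pi^*\alpha.\tag{8}$$

**Computing $\alpha$.** Put $W=K+\sum_j[D_j]$. The sections are disjoint, and the normal bundle of each is the restriction of the vertical tangent bundle. Hence
$$W\cdot[D_j]=K\cdot[D_j]+[D_j]\cdot[D_j]=0,\qquad W\cdot[F]=6+n.$$
Multiplying (8) by $W$ gives
$$(6+n)\langle\alpha,[S_\lambda]\rangle=c\cdot K+\sum_jc\cdot[D_j].$$

By Proposition 4(iii), the map $S_\lambda\to B$ has degree $\lambda^r+O(\lambda^{r-1})$. So on $E_\lambda$ we have $c\cdot K=7b\lambda^r+O(\lambda^{r-1})$. Now apply Proposition 4(iii) to $\mathrm{pr}_j^*c$. Since $\mathrm{pr}_j\circ\sigma$ is homotopic to $s$, we get $c\cdot[D_j]=b\lambda^r+O(\lambda^{r-1})$. Together with Proposition 4(ii), this yields
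$$\frac{\langle\alpha,[S_\lambda]\rangle}{|\chi(S_\lambda)|}\ \longrightarrow\ \frac{7+n}{6+n}=\frac g{g-1}\qquad(\lambda\to\infty).$$
Fix $\lambda$ so large that the ratio exceeds $t$, and put $S=S_\lambda$.

**Closing the fibre.** Remove from $E_\lambda$ disjoint open fibrewise tubular neighbourhoods of the $D_j$. The result is a bundle $Y_0\to S$ whose fibre has genus $4$ and $n$ boundary components. Each class $[D_j]$ restricts to zero on $Y_0$. So (8) gives $c|_{Y_0}=\pi^*\alpha$.

Let $Y\to S$ be the double of $Y_0$ along its boundary. Its fibre is closed of genus $2\cdot4+n-1=g$. The folding map $Y\to Y_0$ commutes with the projections to $S$. Therefore the composite
$$Y\to Y_0\subset E_\lambda\to E$$
pulls $c$ back to $\pi^*\alpha$. Let $\rho$ be the pullback under this composite of the circle action in Proposition 2(i). Then $\mathrm{eu}(\rho)=\pi^*\alpha$, as required. ∎

### Proof of Theorem A

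Given $0<\delta<1/(g-1)$, choose $t$ with $1+\delta<t<g/(g-1)$. Take $Y\to S$ and $\alpha$ from Theorem B, and let $h_0\ge 2$ be the genus of $S$.

For $h\ge h_0$, put $d=\lfloor(h-1)/(h_0-1)\rfloor$. There is a map $\Sigma_h\to S$ of degree $d$: collapse some handles onto a connected $d$-fold cover of $S$. Pull back $Y$, $\rho$ and $\alpha$ along this map. The new class $\alpha_h$ satisfies
$$\langle\alpha_h,[\Sigma_h]\rangle>t\,d\,(2h_0-2)=2th-O(1).$$
For large $h$, this exceeds $2(h+k)-2$ for every integer $0\le k\le\delta h$.

Fibre sum with the trivial bundle over $\Sigma_k$ is pullback along the degree-one collapse $\Sigma_{h+k}\to\Sigma_h$. It therefore leaves the value of $\alpha_h$ on the fundamental class unchanged. Proposition 1 applies to the bundle over $\Sigma_h$ and to all these fibre sums. ∎
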